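\documentclass[11pt,a4paper,abstract=true,headings=small]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\euler}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\drm}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\RCD}{RCD}

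\begin{document}
\title{Failure of unique continuation estimates on manifolds with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\geq 8$ we construct closed, almost Ricci-flat manifolds whose eigenfunctions with one fixed eigenvalue concentrate in an arbitrarily small ball. Hence unique continuation estimates for relatively dense sets do not extend from small to large energies, even under two-sided Ricci curvature bounds, and weak unique continuation fails on the limit spaces. With an additional lower bound on the volume of unit balls, the estimates hold at all energies.
\end{abstract}

\section{Introduction and main results}

Consider the Laplacian $\Delta\geq0$ of a complete Riemannian manifold $M$, a measurable set $S\subset M$, and an energy $E>0$. This paper concerns the inequality
\begin{equation}\label{UCP}
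\Vert\varphi\Vert_{L^2(M)}\leq C\Vert\varphi\Vert_{L^2(S)},\qquad \varphi\in\operatorname{Ran}\chi_{[0,E]}(\Delta),
\end{equation}
known as a quantitative unique continuation estimate or spectral inequality. The question is which geometric data of $M$ are needed to bound $C$.

In $\R^n$, inequality \eqref{UCP} holds at every energy if $S$ is thick \cite{LS}. On a fixed closed manifold it holds for non-empty open sets \cite{DF,LR,JL} and for sets of positive measure \cite{BM}, and it is the standard route to null-controllability of the heat equation. The proofs need a Lipschitz bound for the metric in coordinates. For H\"older coefficients unique continuation can fail \cite{Plis,Miller,Filonov}, although \eqref{UCP} survives at small energies \cite{SS}.

Rose and Tautenhahn \cite{RT} proposed to replace assumptions in coordinates by curvature bounds. They proved \eqref{UCP} for relatively dense sets, uniformly over all manifolds with $\Ric\geq K$, for energies below an explicit threshold. Under the same curvature bound, thickness is necessary for observability of the heat equation \cite{DR}. Deleporte, Lagac\'e and Rouveyrol \cite{DLR} reached all energies and all thick sets under a two-sided bound on the \emph{sectional} curvature, with no assumption on volume or injectivity radius. They asked for the largest class of manifolds on which thickness characterizes the spectral inequality.

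There is a parallel question for limits of manifolds with $\Ric\geq K$, and for $\RCD(K,N)$ spaces: can a non-trivial eigenfunction or harmonic function vanish on an open set? Deng and Zhao \cite{DZ1,DZ2} excluded this for $N=2$, and found examples vanishing to infinite order at one point for $N\geq4$. Honda and Lu \cite{HL} proved unique continuation on non-collapsed limits with two-sided Ricci bounds. We know of no earlier example in the literature with vanishing on an open set.

We show that the restriction to small energies in \cite{RT} cannot be removed, even if the Ricci curvature is arbitrarily small in absolute value. All manifolds are smooth, connected and without boundary. We write $B_r(x)$ for the open ball of radius $r$ about $x$. A set $S$ is \emph{$(R,\rho)$-relatively dense} if $S\cap B_R(x)$ contains a ball of radius $\rho$ for every $x$. It is \emph{$(R,\gamma)$-thick} if $\Vol(S\cap B_R(x))\geq\gamma\Vol(B_R(x))$ for every $x$. Under a lower Ricci bound, relatively dense sets are thick.

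\begin{theorem}\label{thm:main}
Let $n\geq8$ and $\eps>0$. There is $\lambda_0>0$ such that for every $\lambda\geq\lambda_0$ there are closed $n$-dimensional Riemannian manifolds $M_j$, points $p_j\in M_j$ and functions $\varphi_j$, $j\in\N$, with
\[
\lvert\Ric\rvert\leq\eps,\qquad 1\leq\diam M_j\leq2,\qquad \Delta\varphi_j=\lambda\varphi_j,\qquad \Vert\varphi_j\Vert_{L^2(M_j)}=1,
\]
and
\[
\lim_{j\to\infty}\Vert\varphi_j\Vert_{L^2(M_j\setminus B_\eps(p_j))}=0 .
\]
\end{theorem}

\begin{corollary}\label{cor:limit}
Let $n\geq 8$ and $\eps\in(0,1/2)$. There is a compact measured Gromov--Hausdorff limit $Y$ of closed $n$-manifolds with $\lvert\Ric\rvert\leq\eps$ which has diameter at least one and carries a non-zero eigenfunction vanishing outside a ball of radius $\eps$. The $\RCD(-\eps,n+1)$ space $Y\times\R$ carries a non-zero harmonic function vanishing on a non-empty open set.
\end{corollary}

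The failure can also be seen on a single smooth manifold.

\begin{theorem}\label{thm:complete}
Let $n\geq8$ and $\eps>0$. There are $\lambda_0>0$, a complete $n$-manifold $M$ with $\lvert\Ric\rvert\leq\eps$, and points $p_j\in M$ at mutual distance at least $1/\eps$, such that $S=M\setminus\bigcup_jB_\eps(p_j)$ has the following properties. If $I$ is an open interval meeting $[\lambda_0,\infty)$, then
\[
\chi_I(\Delta)\mathbf 1_S\chi_I(\Delta)\geq\kappa\,\chi_I(\Delta)
\]
holds for no $\kappa>0$. The heat equation on $M$ is not null-controllable from $S$ in any time.
\end{theorem}

These examples collapse, and this cannot be avoided.

\begin{theorem}\label{thm:positive}
Let $n\geq2$ and $K,v_0,R,\gamma,E>0$. There is $C=C(n,K,v_0,R,\gamma,E)$ such that \eqref{UCP} holds for every $(R,\gamma)$-thick set in every complete $n$-manifold with $\lvert\Ric\rvert\leq K$ and $\inf_x\Vol(B_1(x))\geq v_0$.
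\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Let $K<0$ and $R\geq5\rho>0$. Take $\eps$ small and rescale the manifolds of Theorem~\ref{thm:main} by the factor $4R$. Then $\Ric\geq K$, the diameter exceeds $3R$, and $M_j\setminus B_\rho(p_j)$ is $(R,\rho)$-relatively dense. So all hypotheses of \cite[Theorem~1.1]{RT} except the energy bound hold, with zero potential, and the conclusion fails.
\item Sectional curvature cannot be replaced by Ricci curvature in the main theorem of \cite{DLR}. Likewise, the doubling estimate of \cite{DF} has no version depending only on $n$, $\lambda$, and bounds for $\lvert\Ric\rvert$ and the diameter.
\item For $n\leq3$ a two-sided Ricci bound is a sectional curvature bound, so \cite{DLR} applies. We do not decide the collapsed case in dimensions $4$ to $7$, or for exact Einstein metrics. Theorem~\ref{thm:positive} is proved by compactness and gives no growth rate in $E$.
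\end{enumerate}
\end{remark}

Let us describe the proof. Suppose that a function $W$ is strictly subharmonic, at each point, along some two-plane containing its gradient. Then H\"ormander's construction \cite{Hor} gives almost harmonic Gaussian bumps which touch $\euler^W$ from below at any given point. This is the classical link between lack of pseudoconvexity and non-uniqueness, cf.~\cite{Alinhac}. We need such a $W$ which tends to $-\infty$ at the boundary of a ball, and in a smooth metric this is impossible.

We therefore insert many Ricci-flat Schwarzschild metrics into the product of $\R^d$ with a tiny flat two-torus, using a surgery due to Anderson \cite{And92}. Seen from $\R^d$, each surgery is a round hole. The main observation is that a hole of radius $b$ allows $W$ to have a logarithmic peak of strength proportional to $b$, \emph{in every dimension $d\geq3$}. Holes at mutual distance $D$ thus compensate a concavity of $W$ of relative size $b/D^2$, while the Ricci curvature they create is of size $b^{d-2}/D^d$. For $d=5$ the first quantity can be large and the second small. We then add up the bumps with generic coefficients so that the sum vanishes transversally, an idea borrowed from Donaldson \cite{Don}. The error can then be written as a potential, and the potential is turned into a metric on one more circle. This accounts for the dimension $8=5+2+1$.

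Section~\ref{sec:tools} contains the Gaussian quasimodes and the weight for one hole. In Section~\ref{sec:surgery} we perform the surgery and construct the bumps, and in Section~\ref{sec:solution} we add them up. The results stated above are proved in Section~\ref{sec:proofs}.

\section{Gaussian quasimodes and a weight on the complement of a ball}\label{sec:tools}

For a metric $g$ and a real function $w$ with $\nabla w(x)\neq0$ we set
\[
\cT_gw(x)=\max\{\operatorname{tr}_\Pi\Hess_gw(x)\colon \Pi\text{ is a two-plane containing }\nabla w(x)\}.
\]
We drop the index if $g$ is Euclidean. Passing from $g$ to $\euler^{2f}g$ adds to the Hessian the tensor $\langle\nabla f,\nabla w\rangle g-\drm f\otimes\drm w-\drm w\otimes\drm f$, whose trace over each such plane vanishes. Hence
\begin{equation}\label{eq:conformal}
\cT_{\euler^{2f}g}w=\euler^{-2f}\cT_gw .
\end{equation}

The first lemma is a form of the construction in \cite{Hor}. We include the proof since we need polynomial dependence on the data.

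\begin{lemma}\label{lem:gauss}
For $d\geq2$ and $m\in\N$ there are $k_1,k_2\in\N$ with the following property. Let $\Lambda\geq2$. On $\{\lvert y\rvert<1/\Lambda\}\subset\R^d$ let $g\geq\Lambda^{-1}\lvert\drm y\rvert^2$ be a metric, $Z$ a real vector field and $w$ a real function, all smooth with $C^{k_1}$-norm at most $\Lambda$. Assume $w(0)=0$ and $\lvert\nabla w(0)\rvert\geq1/\Lambda$. Let $\xi$ be orthogonal to $\nabla w(0)$ and of the same length, and assume that the trace of $\Hess_gw(0)$ over the span of these two vectors is at least $1/\Lambda$. Put $L=-\Delta_g+Z$.

Then there is a smooth complex function $\Phi$ on $\{\lvert y\rvert<\Lambda^{-k_1}\}$ with
\[
\Phi(0)=0,\qquad\nabla\Phi(0)=\nabla w(0)+\ii\xi,\qquad\Vert\Phi\Vert_{C^2}\leq\Lambda^{k_1},
\]
and for every $\tau\geq\Lambda^{k_2}$ there is $a\in C_{\mathrm c}^\infty(\{\lvert y\rvert<\tau^{-1/3}\})$ with $a(0)=1$ and $\lvert\partial a\rvert\leq\tau^{2/5}$, such that $U=a\euler^{\tau\Phi}$ satisfies
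\[
\lvert\partial^jU\rvert\leq\tau^{15}\euler^{\tau w},\qquad\lvert\partial^jLU\rvert\leq\tau^{-m-1}\euler^{\tau w},\qquad 0\leq j\leq14 .
\]
\end{lemma}

\begin{proof}
Call a quantity controlled if it is bounded by a power of $\Lambda$ depending only on $d$ and $m$. We make a quadratic change of coordinates, controlled together with its inverse on a ball of controlled inverse radius. After it, $g_{ij}=\delta_{ij}+O(\lvert y\rvert^2)$, $\nabla w(0)=\mu e_1$ and $\xi=\mu e_2$, with $\mu$ and $1/\mu$ controlled. Write $z=y_1+\ii y_2$ and $y'=(y_3,\dots,y_d)$. On $\{y'=0\}$ the quadratic Taylor term of $w$ equals $c_0\lvert z\rvert^2+\Re(c_1z^2)$ with $c_0\geq1/(4\Lambda)$ and $c_1\in\mathbb C$. Let $J=3(m+18)$ and
\[
\Phi=\mu z+c_1z^2-c_2\lvert y'\rvert^2+\Phi_3+\dots+\Phi_J,
\]
where $\Phi_j$ is a homogeneous polynomial of degree $j$. For a large controlled $c_2$, the quadratic term of $w-\Re\Phi$ is at least $c_0\lvert y\rvert^2/2$.

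Extend the metric complex bilinearly. Then $\langle\nabla\Phi,\nabla\Phi\rangle=O(\lvert y\rvert^2)$. For $j\geq3$, its Taylor term of degree $j-1$ is $2\mu(\partial_1+\ii\partial_2)\Phi_j$ plus terms determined by the part of $\Phi$ of degree less than $j$. The operator $\partial_1+\ii\partial_2$ maps the homogeneous polynomials of degree $j$ onto those of degree $j-1$. So we can choose the $\Phi_j$ successively, with controlled coefficients, such that $\langle\nabla\Phi,\nabla\Phi\rangle=O(\lvert y\rvert^J)$. In the same way we find polynomials $a_0,\dots,a_J$ with controlled coefficients such that $a_0(0)=1$, $a_l(0)=0$ for $l\geq1$, and
\[
r_l:=2\langle\nabla\Phi,\nabla a_l\rangle+a_lL\Phi+La_{l-1}=O(\lvert y\rvert^J),\qquad a_{-1}:=0 .
\]
With $\tilde a=\sum_l\tau^{-l}a_l$ we have
\[
L(\tilde a\euler^{\tau\Phi})=\Bigl(\tau^2\langle\nabla\Phi,\nabla\Phi\rangle\tilde a+\sum_{l}\tau^{1-l}r_l+\tau^{-J}La_J\Bigr)\euler^{\tau\Phi}.
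\]
Return to the original coordinates and let $k_2$ be large. On $\{\lvert y\rvert\leq\tau^{-1/3}\}$, the derivatives of this expression up to order $14$ are bounded by a controlled multiple of $\tau^{16-J/3}\euler^{\tau\Re\Phi}=\tau^{-m-2}\euler^{\tau\Re\Phi}$. On the same ball $\Re\Phi\leq w-\lvert y\rvert^2/c_3$ with $c_3$ controlled. Put $a=\chi(\tau^{1/3}y)\tilde a$, where $\chi$ is supported in the open unit ball and equals one for $\lvert y\rvert\leq 1/2$. Terms containing a derivative of $\chi$ gain the factor $\exp(-\tau^{1/3}/(4c_3))$. All claims follow if $k_2$ is large enough.
\end{proof}

The next lemma provides the logarithmic peak. It has no analogue for a smooth function $F$ on all of $\R^5$: by (a), $F-X_1$ would attain its maximum, and there $\cT F\leq0$.

\begin{lemma}\label{lem:weight}
There are $\sigma,c,C>0$ and smooth real functions $F_+,F_-$ on a neighbourhood of $\Omega=\{X\in\R^5\colon r=\lvert X\rvert\geq1\}$ with the following properties.
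\begin{enumerate}[(a)]
\item On $\Omega$, all derivatives of $F_\pm$ of positive order are bounded, and
\[
\lvert F_\pm-X_1+\sigma\log r\rvert\leq Cr^{-1/10},\qquad\lvert\nabla^2F_\pm\rvert\leq Cr^{-2}.
\]
\item Near the unit sphere, $\partial_rF_\pm\geq c$.
\item For every $X\in\Omega$ there is a sign $*\in\{+,-\}$ with
\[
F_*(X)=\max\{F_+(X),F_-(X)\},\qquad\lvert\nabla F_*(X)\rvert\geq c,\qquad\cT F_*(X)\geq cr^{-21/10}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varrho=\lvert(X_2,\dots,X_5)\rvert$ and $\zeta=X_1+\ii\varrho=r\euler^{\ii\theta}$. A smooth function $F$ of $\zeta$ which is invariant under conjugation defines a smooth function of $X$. Its gradient lies in a plane through $e_1$ and $X$, and the trace of the Hessian over this plane is the planar Laplacian. Off the axis we may instead use the plane spanned by $\nu=\nabla F/\lvert\nabla F\rvert$ and a vector orthogonal to $e_1$ and $X$. This gives two lower bounds,
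\begin{equation}\label{eq:two}
\cT F\geq(\partial_1^2+\partial_\varrho^2)F\qquad\text{and}\qquad\cT F\geq\Hess F(\nu,\nu)+\varrho^{-1}\partial_\varrho F .
\end{equation}

Let $G=\Re(\zeta+1/\zeta)$. Then $\partial_rG=0$ on the unit sphere, and the only critical points of $G$ are $\pm e_1$, with Hessians $\pm\operatorname{diag}(2,-2,-2,-2,-2)$. For $G$, the second bound in \eqref{eq:two} equals
\[
2r^{-3}(\cos3\theta-\cos\theta)+O(r^{-5}),
\]
which is positive for $\theta=2\pi/3$ and large $r$. Fix a closed disc $\mathcal D\subset\{r>1,\ \varrho>0\}$ on which this bound is positive, and let $\zeta_0$ be its centre. Let $k$ be a smooth, conjugation invariant function on $\mathbb C$ which equals $-\log\lvert(\zeta-\zeta_0)(\zeta-\bar\zeta_0)\rvert$ outside $\mathcal D$ and its mirror image. For small $\sigma>0$ define
\[
F=G+\sigma\bigl(k(\zeta)+k(1/\bar\zeta)-k(0)+\log r+r^{-1/10}\bigr).
\]
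Since $k(\zeta)=-2\log r+O(1/r)$, the function $F$ satisfies (a). On the unit sphere $\partial_rF=9\sigma/10$, which is (b). On $\mathcal D$, the second bound in \eqref{eq:two} stays positive if $\sigma$ is small. Elsewhere in $\Omega$, the planar Laplacian of $F$ equals $\sigma r^{-21/10}/100$.

It remains to deal with critical points. For small $\sigma$, the function $F$ has exactly one critical point near each of $\pm e_1$, lying on the axis by symmetry, and no others in $\Omega$. On the axis near $\pm e_1$ we have $\partial_rF=\pm(1-r^{-2})+\sigma(9/10+O(\lvert r-1\rvert))$. Hence the critical point near $e_1$ lies outside $\Omega$, and the critical point $X^{\mathrm c}$ near $-e_1$ lies in its interior. We have $\Hess F(X^{\mathrm c})=\operatorname{diag}(-a,a',a',a',a')$ with $a>0$, and $a'>a$ because the planar Laplacian is positive. For \emph{every} unit vector $\nu$ there is a unit vector $\xi$ orthogonal to $\nu$ and $e_1$, and the trace of this matrix over their span is at least $a'-a$.

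Choose a small ball $B\subset\{r>1\}$ about $X^{\mathrm c}$ on which $\varrho^{-1}\partial_\varrho F>0$ and $\lvert\Hess F-\Hess F(X^{\mathrm c})\rvert\leq(a'-a)/8$. Let $0\leq\chi\in C_{\mathrm c}^\infty(B)$ equal one near $X^{\mathrm c}$, and set
\[
F_\pm=F\pm\sigma'\chi X_2 .
\]
For small $\sigma'>0$ we have $\cT F_\pm\geq(a'-a)/2$ at all non-critical points in $B$. Given $X$, let $*$ be the sign of $X_2$, with either choice if $X_2=0$. Then $F_*(X)$ is the maximum. Near $X^{\mathrm c}$ we have $\lvert\partial_2F_*(X)\rvert=\varrho^{-1}\partial_\varrho F\,\lvert X_2\rvert+\sigma'\geq\sigma'$. On the rest of $\Omega$, $\lvert\nabla F\rvert$ is bounded below, and so is $\lvert\nabla F_\pm\rvert$ if $\sigma'$ is small.
\end{proof}

\section{Schwarzschild surgery and peak functions}\label{sec:surgery}

The construction depends on a large number $A$, a small number $\ell_0$ chosen after $A$, and a collapsing parameter $0<\delta<\ell_0^{12}$. No constant below depends on $\delta$. On the unit ball of $\R^5$ put
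\[
\ell(x)=1-\lvert x\rvert,\qquad\tau(x)=\ell(x)^{-A}.
\]
In the shell $\Sigma=\{\delta^{1/12}\leq\ell\leq\ell_0\}$ choose a maximal family of points $x_i$ such that the balls $B_{D_i}(x_i)$ are disjoint, where $\ell_i=\ell(x_i)$ and $D_i=\ell_i^7$. The family is finite, and the balls $B_{3D_i}(x_i)$ cover $\Sigma$.

Let $T_\delta=\R^2/\delta\Z^2$ and $\beta=4^{4/3}\pi/3$. The lengths of the primitive lattice vectors $\delta(k,1)$, $k\geq0$, start at $\delta$ and have gaps at most $\delta$. So we can choose primitive vectors $\mathbf v_i$ with
\[
\lvert\mathbf v_i\rvert=\beta b_i,\qquad\ell_i^{12}\leq b_i\leq2\ell_i^{12}.
\]
Let $Q=\R^5\setminus\bigcup_iB_{b_i}(x_i)$. Fix a smooth $\chi\colon\R\to[0,1]$ which equals one on $(-\infty,1/2]$ and zero on $[3/4,\infty)$, and define on $Q$
\[
s(x)=\sum_i\chi\Bigl(\frac{\lvert x-x_i\rvert}{D_i}\Bigr)\frac{b_i^3}{\lvert x-x_i\rvert^3}.
\]
Over $B_{D_i}(x_i)$ we replace the flat metric of $Q\times T_\delta$ by
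\begin{equation}\label{eq:metric}
(1+s)^{4/3}\lvert\drm x\rvert^2+\Bigl(\frac{1-s}{1+s}\Bigr)^2\drm\theta_1^2+\drm\theta_2^2,
\end{equation}
where $(\theta_1,\theta_2)$ are orthonormal coordinates on $\R^2$ in which $\mathbf v_i=(\beta b_i,0)$. Over the \emph{horizon} $\{\lvert x-x_i\rvert=b_i\}$ we collapse each $\theta_1$-circle to a point. We call the resulting space $N_\delta$.

For $\lvert x-x_i\rvert\leq D_i/2$, substitute $\lvert x-x_i\rvert=b_i\euler^t$ and $\alpha=2\pi\theta_1/(\beta b_i)$. Then \eqref{eq:metric} becomes $b_i^2\hat g+\drm\theta_2^2$, where
\begin{equation}\label{eq:ghat}
\hat g=\bigl(2\cosh\tfrac{3t}2\bigr)^{4/3}(\drm t^2+g_{\bS^4})+\tfrac49\,2^{4/3}\tanh^2\bigl(\tfrac{3t}2\bigr)\,\drm\alpha^2 .
\end{equation}
This is the Ricci-flat Riemannian Schwarzschild metric on $\R^2\times\bS^4$, see \cite{Tang,And92}. It is smooth in the coordinates $p+\ii q=t\euler^{\ii\alpha}$ on $\R^2$. Since $\mathbf v_i$ is primitive, $\delta\Z^2/\Z\mathbf v_i\cong\Z$ acts freely, by rotations in $\alpha$ combined with non-zero translations in $\theta_2$. Hence $N_\delta$ is a smooth complete $7$-manifold.

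Its Ricci curvature vanishes except over the annuli $D_i/2\leq\lvert x-x_i\rvert\leq D_i$. There $s$ and its first two derivatives are $O(b_i^3/D_i^5)=O(\ell_i)$. Thus, with absolute constants,
\begin{equation}\label{eq:curvature}
\lvert\Ric\rvert\leq C\ell_0\quad\text{on }N_\delta,\qquad\lvert\nabla^j\mathrm{Rm}\rvert\leq C_j\ell^{-12(j+2)}\quad\text{for }\lvert x\rvert<1 .
\end{equation}
The torus $T_\delta$ acts isometrically, and its orbits are the fibres of the $1$-Lipschitz projection $x\colon N_\delta\to Q$. We identify invariant functions with functions on $Q$. A segment in $\R^5$ can be led around the holes along great circles, and $2^{2/3}\pi/2<3$. So every point over $x$ is within distance $3\lvert x-x'\rvert$ of the fibre over $x'$. In particular, the \emph{core} $\cK=\{\lvert x\rvert\leq1\}\subset N_\delta$ has diameter at most $7$. Outside a compact subset of the interior of $\cK$, the metric is the flat product.

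We now define the weight. Let $W_0=-\tau$ and $\mu_i=b_i\lvert\nabla W_0(x_i)\rvert=Ab_i\ell_i^{-A-1}$. Near $x_i$ we use the coordinates $X=O_i(x-x_i)/b_i$, where the orthogonal matrix $O_i$ takes the direction of $\nabla W_0(x_i)$ to $e_1$. For $b_i\leq\lvert x-x_i\rvert\leq5D_i$ put
\begin{equation}\label{eq:Wi}
W_i^\pm=\mu_i\Bigl(F_\pm(X)-X_1+\sigma\log\frac{4D_i}{b_i}\Bigr)
=\mu_i\Bigl(\sigma\log\frac{4D_i}{\lvert x-x_i\rvert}+O(\lvert X\rvert^{-1/10})\Bigr).
\end{equation}
If $\ell_0$ is small, then $D_i/b_i$ is large. Hence $W_i^\pm>0$ for $\lvert x-x_i\rvert\leq3D_i$, and $W_i^\pm<0$ for $\lvert x-x_i\rvert\geq9D_i/2$. Therefore
\[
W=W_0+\max\bigl\{0,\max_{i,\pm}W_i^\pm\bigr\},
\]
where only the functions defined at the given point are counted, is locally Lipschitz on $Q\cap B_1(0)$. For small $\ell_0$ it satisfies
\begin{equation}\label{eq:W}
\lvert\nabla W\rvert\leq CA\tau^2,\qquad W\leq-\tau/2 .
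\end{equation}

\begin{proposition}\label{prop:peak}
For every $m\in\N$ there is $A\geq1$ such that for every sufficiently small $\ell_0$ there are $c,C>0$ with the following property. For all $\delta<\ell_0^{12}$ and all $x_0\in Q$ with $\ell(x_0)\geq\delta^{1/12}$ there is a real invariant function $u\in C^\infty(N_\delta)$, supported in $\{\lvert x-x_0\rvert\leq\ell(x_0)/2\}$, such that $u\geq c\tau^{-1}\euler^W$ at $x_0$ and
\[
\lvert\nabla^ju\rvert\leq C\tau^{16}\euler^W,\qquad\lvert\nabla^j\Delta u\rvert\leq C\tau^{-m}\euler^W,\qquad0\leq j\leq14 .
\]
\end{proposition}

\begin{proof}
If $\ell(x_0)>\ell_0$, then $\tau$, $W$ and the inverse radii of the holes are bounded on the prescribed support, independently of $\delta$. So it suffices to take a cutoff function with uniformly bounded derivatives which equals one at $x_0$ and is constant near each horizon.

Now let $x_0\in\Sigma$. In the rest of the proof $\ell$ and $\tau$ denote the values at $x_0$; on the prescribed support these functions change only by bounded factors. The maximum defining $W(x_0)$ is attained by some $W_i^*$ with $\lvert x_0-x_i\rvert\leq9D_i/2$, and we take the sign $*$ from Lemma~\ref{lem:weight}(c). Then $w=W_0+W_i^*$ satisfies $w\leq W$ on $Q\cap B_{D_i/2}(x_0)$, with equality at $x_0$. In the coordinates $X$,
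\[
w=\mathrm{const}+\mu_i(F_*+P),\qquad P=\frac{W_0-W_0(x_i)}{\mu_i}-X_1 .
\]
We have $\nabla_XP(0)=0$ and $\lvert X\rvert\leq C\ell^{-5}$. Hence $\lvert\nabla_X^2P\rvert\leq CA\ell^{11}$ and $\lvert\nabla_XP\rvert\leq CA\ell^{11}\lvert X\rvert\leq CA\ell^6$. At $x_0$, adding $P$ to $F_*$ therefore changes $\cT$ by at most
\[
C\bigl(\lvert\nabla_X^2P\rvert+\lvert\nabla_X^2F_*\rvert\,\lvert\nabla_XP\rvert\bigr)\leq CA\ell^{11},
\]
whereas $\lvert X\rvert^{-21/10}\geq c\ell^{21/2}$. So for small $\ell_0$ we have at $x_0$
\begin{equation}\label{eq:good}
\lvert\nabla_X(F_*+P)\rvert\geq c,\qquad\cT(F_*+P)\geq c\lvert X\rvert^{-21/10}.
\end{equation}
Let $\Lambda=\ell^{-12}$ and $t_*=\Lambda^{-k_1-2}$, where $k_1$ is the exponent of Lemma~\ref{lem:gauss} for $d=6$. We distinguish two cases.

\smallskip\noindent
\emph{First case: $\lvert x_0-x_l\rvert\geq b_l\euler^{t_*}$ for all $l$.} On invariant functions, $-\Delta$ acts as $-\Delta_g+Z$ with
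\[
g=(1+s)^{4/3}\lvert\drm x\rvert^2,\qquad Z=\nabla_g\log\frac{1-s}{1+s}.
\]
On the ball of radius $\ell^{13}t_*$ about $x_0$ we have $1-s\geq ct_*$. By \eqref{eq:conformal} and \eqref{eq:good}, Lemma~\ref{lem:gauss} applies in dimension five to $(w-w(x_0))/\tau$, with $\ell^{-k}$ in place of $\Lambda$. The exponent $k$ depends only on $m$, because $\mu_i/\tau$ is comparable to $A\ell^{11}$ and factors depending on $A$ are absorbed by taking $\ell_0$ small. Passing from partial derivatives to covariant derivatives on $N_\delta$ costs another power of $1/\ell$ which depends only on $m$. We choose $A$ so large that $\tau=\ell^{-A}$ exceeds this power and is admissible in the lemma. Then $u=\euler^{w(x_0)}\Re U$ has the required properties.

\smallskip\noindent
\emph{Second case: $\lvert x_0-x_l\rvert=b_l\euler^{t_0}$ with $0\leq t_0<t_*$ for some $l$.} By \eqref{eq:Wi}, $W_l^\pm(x_0)\geq\mu_l(\sigma\log(D_l/b_l)-C)$, while all other terms in the maximum are at most $C\mu_l$. Hence $l=i$. Write $X=\euler^t\omega$ with $\omega\in\bS^4$. The formula for $w$ makes sense for small $t$ of either sign, and $\partial_tw\geq c\mu_i$ by Lemma~\ref{lem:weight}(b). Near $\{0\}\times\bS^4\subset\R^2\times\bS^4$ define
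\[
\tilde w(p,q,\omega)=w(\euler^p\omega).
\]
Since $p\leq t$, we have $\tilde w\leq W$, with equality at the point $y_0=(t_0,0,\omega_0)$ over $x_0$.

The hypersurface $\{q=0\}$ is the fixed point set of an isometry of $\hat g$, so it is totally geodesic. By \eqref{eq:ghat}, it is conformal to Euclidean space through $X=\euler^p\omega$. The gradient of $\tilde w$ is tangent to it. By \eqref{eq:conformal} and \eqref{eq:good}, Lemma~\ref{lem:gauss} applies at $y_0$ to $\hat g$, $Z=0$ and $(\tilde w-w(x_0))/\tau$, with $\Lambda=\ell^{-12}$ and with $\xi$ tangent to $\{q=0\}$, provided $A$ is large.

Let $\bar U$ be the average of the resulting function $U$ over the rotations of $\R^2$. It defines a smooth invariant function on $N_\delta$, on which $\Delta$ acts as $b_i^{-2}\Delta_{\hat g}$. The rotations preserve $\hat g$ and $W$, and $b_i^{-16}\leq\tau$ for large $A$. So $\euler^{w(x_0)}\bar U$ satisfies the required upper bounds.

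It remains to exclude cancellation in $\bar U(y_0)$. We have $\partial_q\Phi(y_0)=0$ and
\[
\Lambda^{-1}\leq c\mu_i/\tau\leq\Re\partial_p\Phi(y_0)\leq\lvert\partial_p\Phi(y_0)\rvert\leq C\mu_i/\tau\leq1
\]
with absolute constants $c,C$. Thus $z=\tau t_0\partial_p\Phi(y_0)$ satisfies $\lvert z\rvert\leq\tau$ and lies in a fixed sector $\{\Re z\geq c\lvert z\rvert\}$. Let $y_\alpha=(t_0\cos\alpha,t_0\sin\alpha,\omega_0)$ and $h_\alpha=\lvert z\rvert(1-\cos\alpha)$. Then
\[
\lvert y_\alpha-y_0\rvert^2=2t_0^2(1-\cos\alpha)\leq2\Lambda t_0h_\alpha/\tau .
\]
By Taylor's formula and the choice of $t_*$,
\[
\tau\Phi(y_\alpha)=-z(1-\cos\alpha)+O(h_\alpha/\Lambda),\qquad a(y_\alpha)=1+O(\tau^{-1/10}h_\alpha^{1/2}).
\]
Consequently,
\[
\bigl\lvert U(y_\alpha)-\euler^{-z(1-\cos\alpha)}\bigr\rvert\leq C(\Lambda^{-1}+\tau^{-1/10})\euler^{-ch_\alpha}.
\]
The mean of $\euler^{-ch_\alpha}$ over $\alpha$ is at most $C(1+\lvert z\rvert)^{-1/2}$. The mean of $\euler^{-z(1-\cos\alpha)}$ is $\euler^{-z}I_0(z)$, where $I_0$ is the modified Bessel function. All zeros of $I_0$ are non-zero and purely imaginary, and $\euler^{-z}I_0(z)\sim(2\pi z)^{-1/2}$ as $z\to\infty$ in the sector. So $\lvert\euler^{-z}I_0(z)\rvert\geq c(1+\lvert z\rvert)^{-1/2}$ there. For small $\ell_0$ we conclude that $\lvert\bar U(y_0)\rvert\geq c\tau^{-1/2}$. We take for $u$ the real part of a suitable unimodular multiple of $\euler^{w(x_0)}\bar U$.
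\end{proof}

\section{Approximate solutions with compact support}\label{sec:solution}

We use the following case of Yomdin's quantitative Sard theorem.

\begin{proposition}[{\cite{Yomdin}, \cite[Theorem~9.2]{YC}}]\label{prop:sard}
There is an absolute constant $C$ such that the following holds. If $G$ is a real function on the closed unit ball of $\R^7$ with $\Vert G\Vert_{C^{14}}\leq\Gamma$, and $0<\eta\leq\Gamma$, then $\{G(y)\colon\lvert\nabla G(y)\rvert\leq\eta\}$ can be covered by $C(\Gamma/\eta)^{1/2}$ intervals of length $\eta$.
\end{proposition}

On a Riemannian manifold, $\Vert\cdot\Vert_{C^2}$ is defined by covariant derivatives.

\begin{proposition}\label{prop:block}
Let $\eps>0$. There are $A$, $\ell_0$ and $C$ such that for all $\delta<\ell_0^{12}$ the manifold $N_\delta$ satisfies $\lvert\Ric\rvert\leq\eps$ and carries smooth real functions $v_\delta,V_\delta$, supported in the interior of $\cK$, with
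\[
\Vert V_\delta\Vert_{C^2}\leq C,\qquad\Vert v_\delta\Vert_{L^2}=1,\qquad\lim_{\delta\to0}\Vert(\Delta+V_\delta)v_\delta\Vert_{L^2}=0 .
\]
\end{proposition}

\begin{proof}
Fix $A$ and $\ell_0$ according to Proposition~\ref{prop:peak} with $m=4000$, and with $\ell_0$ so small that \eqref{eq:curvature} gives $\lvert\Ric\rvert\leq\eps$. From now on constants may depend on $A$ and $\ell_0$.

\smallskip\noindent
\emph{Step 1: a sum of peak functions.} Let $Q_\delta=Q\cap\{\ell\geq\delta^{1/12}\}$. Choose a maximal family of points $z_k\in Q_\delta$ such that the Euclidean balls $B_{r_k/10}(z_k)$ are disjoint, where $\tau_k=\tau(z_k)$, $r_k=c_1\tau_k^{-17}$, and $c_1$ is small. Comparing volumes gives
\begin{equation}\label{eq:count}
\#\{k\colon\tau_k\leq T\}\leq CT^{85},\qquad T\geq1 .
\end{equation}
Let $u_k$ be the function of Proposition~\ref{prop:peak} for $z_k$, and let $B_k\subset N_\delta$ be a ball of radius $r_k$ centred over $z_k$. Every fibre over $Q_\delta$ meets some $B_k$. By \eqref{eq:W}, the functions $\tau$ and $\euler^W$ change only by bounded factors on $B_k$. For small $c_1$ we therefore have on $B_k$
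\begin{equation}\label{eq:uk}
u_k\geq c\tau^{-1}\euler^W,\qquad r_k^j\lvert\nabla^ju_k\rvert\leq Cu_k,\quad j\leq14 .
\end{equation}
For arbitrary $\omega_k\in[0,1]$, the finite sum $u=\sum_k\omega_ku_k$ satisfies, by \eqref{eq:count},
\begin{equation}\label{eq:upper}
\lvert\nabla^ju\rvert\leq C\tau^{101}\euler^W,\qquad\lvert\nabla^j\Delta u\rvert\leq C\tau^{85-m}\euler^W,\qquad j\leq14 .
\end{equation}

\smallskip\noindent
\emph{Step 2: transversality.} Let the $\omega_k$ be independent and uniformly distributed. Parametrize $B_k$ by the unit ball of $\R^7$ through $y\mapsto\exp(r_ky)$. This map need not be injective. By \eqref{eq:curvature}, however, the pulled back metric divided by $r_k^2$ is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives. The pullback of $u/u_k$ has the form $\omega_k+G_k$, where $G_k$ does not depend on $\omega_k$. By \eqref{eq:uk} and \eqref{eq:upper}, $\Vert G_k\Vert_{C^{14}}\leq C\tau_k^{102}$.

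Call $k$ bad if $\lvert\omega_k+G_k\rvert+\lvert\nabla G_k\rvert\leq c_2\tau_k^{-274}$ at some point. Conditioning on the other coefficients and using Proposition~\ref{prop:sard}, we see that this has probability at most
\[
C\bigl(\tau_k^{102}\cdot c_2\tau_k^{-274}\bigr)^{1/2}=Cc_2^{1/2}\tau_k^{-86}.
\]
By \eqref{eq:count}, these probabilities add up to less than one if $c_2$ is small, independently of $\delta$. Fix coefficients for which no $k$ is bad. Then \eqref{eq:uk} and the invariance of $u$ give
\begin{equation}\label{eq:lower}
\lvert u\rvert+\lvert\nabla u\rvert\geq c\tau^{-275}\euler^W\qquad\text{over }Q_\delta .
\end{equation}

\smallskip\noindent
\emph{Step 3: the potential.} Let $\eta=\exp(-\delta^{-A/12}/2)$ and define
\[
H=u^2+\lvert\nabla u\rvert^2+\eta^2,\qquad h=\frac{\Delta u}{2H},\qquad v=u\euler^{hu},
\]
\[
V=-2hu+2\langle\nabla u,\nabla h\rangle-\Delta(hu)+\lvert\nabla(hu)\rvert^2 .
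\]
The product rule gives
\[
\euler^{-hu}\Delta v=\Delta u-2h\lvert\nabla u\rvert^2-u\bigl(2\langle\nabla u,\nabla h\rangle-\Delta(hu)+\lvert\nabla(hu)\rvert^2\bigr).
\]
Since $\Delta u-2h\lvert\nabla u\rvert^2=2hu^2+2h\eta^2$, this means
\begin{equation}\label{eq:identity}
(\Delta+V)v=2h\eta^2\euler^{hu}.
\end{equation}
By \eqref{eq:W}, $\euler^W\leq\eta$ where $0<\ell\leq\delta^{1/12}$. Together with \eqref{eq:lower}, this shows that $H\geq c\tau^{-550}\euler^{2W}$ in the whole interior of $\cK$. Now \eqref{eq:upper} yields $\lvert\nabla^jH\rvert\leq C\tau^{752}H$ for $j\leq4$, and hence
\[
\lvert\nabla^jh\rvert\leq C\tau^{85-m+550+4\cdot752}\euler^{-W}\leq C\tau^{-101}\euler^{-W},\qquad j\leq4 .
\]
Thus $\lvert hu\rvert\leq C$ and $\Vert V\Vert_{C^2}\leq C$. Moreover, $\lvert2h\eta^2\rvert\leq\eta\lvert\Delta u\rvert H^{-1/2}\leq C\eta$. As $\Vol(\cK)\leq C\delta^2$, identity \eqref{eq:identity} gives $\Vert(\Delta+V)v\Vert_{L^2}\leq C\eta\delta$.

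Finally, near $x=0$ the metric is flat, $\lvert u\rvert+\lvert\nabla u\rvert\geq c$, and $u$ is bounded in $C^2$. So $\lvert u\rvert\geq c$ over a ball of fixed radius, and $\Vert v\Vert_{L^2}\geq c\delta$. Since $\eta\to0$ as $\delta\to0$, the functions $V_\delta=V$ and $v_\delta=v/\Vert v\Vert_{L^2}$ have the required properties.
\end{proof}

\section{Unique continuation estimates and two-sided Ricci curvature bounds}\label{sec:proofs}

We first trade the potential for one more dimension.

\begin{lemma}\label{lem:circle}
Let $(N,g)$ be a $7$-manifold with $\lvert\Ric\rvert\leq\eps/2$, and let $V$ be smooth with $\Vert V\Vert_{C^2}\leq C_0$. If $\lambda\geq\lambda_0(\eps,C_0)$, there is a smooth function $f$, vanishing where $V$ does, such that $\Vert f\Vert_{C^2}\leq C(C_0)/\lambda$ and the metric
\[
\tilde g=\euler^{2f}g+\lambda^{-1}\euler^{-10f}\drm\vartheta^2\qquad\text{on }N\times\R/2\pi\Z
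\]
satisfies $\lvert\Ric\rvert\leq\eps$ and
\[
(\Delta_{\tilde g}-\lambda)(\psi\cos\vartheta)=\euler^{-2f}\bigl((\Delta_g+V)\psi\bigr)\cos\vartheta,\qquad\psi\in C^\infty(N).
\]
\end{lemma}

\begin{proof}
For large $\lambda$, let $f$ be the small solution of $\euler^{12f}-\euler^{2f}=V/\lambda$. By the formulas for conformal changes and warped products, the Ricci tensor of $\tilde g$ differs from that of $g$ by terms of size $O(\Vert f\Vert_{C^2})$. The volume density of $\tilde g$ relative to the product metric is $\euler^{2f}$. Therefore
\[
\Delta_{\tilde g}(\psi\cos\vartheta)=(\euler^{-2f}\Delta_g\psi+\lambda\euler^{10f}\psi)\cos\vartheta,
\]
which is the asserted identity.
\end{proof}

In the next two proofs we may assume that $\eps$ is small. We may also assume $n=8$, since we can multiply by a flat torus of tiny diameter. Put $r=\eps/100$. We apply Proposition~\ref{prop:block} with $\eps r^2/2$ in place of $\eps$ and scale all lengths by $r$. We keep the names $\cK,v_\delta,V_\delta$ for the rescaled objects, with $v_\delta$ normalized again. The core now has $\lvert\Ric\rvert\leq\eps/2$ and diameter at most $7r$. It can replace $\overline{B_r(0)}\times T_{r\delta}$ in any manifold which contains a flat neighbourhood of this set.

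\begin{proof}[Proof of Theorem~\ref{thm:main}]
Insert the core into $(\R^5/\Z^5)\times T_{r\delta}$. This gives a closed $7$-manifold $N$ with $\lvert\Ric\rvert\leq\eps/2$ and diameter close to $\sqrt5/2$. We have to turn the approximate solution $v_\delta$ into an exact one.

Fix a smooth $\chi\colon\R^5/\Z^5\to[0,1]$ which vanishes on $B_r(0)$ and equals one outside $B_{2r}(0)$. For $t\in[0,1]$ let $e_1(t)\leq e_2(t)\leq\dots$ be the eigenvalues of $\Delta+V_\delta+t\chi$ on $N$. They are non-decreasing in $t$. Put $\eta_\delta=\delta+\Vert(\Delta+V_\delta)v_\delta\Vert_{L^2}$. Since $\chi v_\delta=0$, for every $t$ some eigenvalue lies in $[-\eta_\delta,\eta_\delta]$.

The number of eigenvalues of $\Delta$ below a given level is bounded in terms of the level, the dimension, the diameter and the lower Ricci bound \cite{LY}. As $V_\delta$ is uniformly bounded, at most $k_0$ of the intervals $\{t\colon\lvert e_k(t)\rvert\leq\eta_\delta\}$ are non-empty, with $k_0$ independent of $\delta$. They cover $[0,1]$, so one of them has length at least $1/k_0$. By analytic perturbation theory \cite[Chapter~VII]{Kato}, the corresponding $e_k$ is piecewise analytic, and $e_k'(t)=\int\chi\psi_t^2$ for a real normalized eigenfunction $\psi_t$. Hence there is $t$ with
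\[
\lvert e_k(t)\rvert\leq\eta_\delta,\qquad\int_N\chi\psi_t^2\leq2k_0\eta_\delta .
\]
The potential $V=V_\delta+t\chi-e_k(t)$ is bounded in $C^2$ independently of $\delta$, and $(\Delta+V)\psi_t=0$.

By Lemma~\ref{lem:circle}, for every $\lambda\geq\lambda_0$ the function $\psi_t\cos\vartheta$ is an eigenfunction with eigenvalue $\lambda$ on a closed $8$-manifold with $\lvert\Ric\rvert\leq\eps$. Here $\lambda_0$ does not depend on $\delta$. After enlarging $\lambda_0$, the diameter lies in $[1,2]$, and $\{\chi<1\}\times\R/2\pi\Z$ lies in a ball of radius $\eps$. The proportion of the squared $L^2$-norm outside this ball is $O(\eta_\delta)$. Letting $\delta\to0$ along a sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Take $\lambda_0$ as in Lemma~\ref{lem:circle} for the potentials $V_\delta$, and large compared with $\eps^{-2}$. Let $(\lambda_j)$ be dense in $[\lambda_0,\infty)$, and let $\delta_j\to0$. On $\R^5\times(\R^2/\Z^2)\times\R/2\pi\Z$ consider
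\[
\lvert\drm x\rvert^2+\euler^{2f_1(x_1)}g_{\R^2/\Z^2}+\euler^{2f_2(x_1)}\drm\vartheta^2,
\]
where $x_1$ is the first coordinate, and $\euler^{f_1}=r\delta_j$ and $\euler^{f_2}=\lambda_j^{-1/2}$ on an interval $[t_j-1,t_j+1]$. If $t_j$ increases fast enough, $f_1$ and $f_2$ can be chosen with first and second derivatives so small that $\lvert\Ric\rvert\leq\eps$. Over each ball $B_r(t_je_1)$ insert the core with parameter $\delta_j$, and apply Lemma~\ref{lem:circle} there with $V_{\delta_j}$ and $\lambda_j$. The resulting manifold $M$ is complete. It carries normalized functions $\varphi_j\in C_{\mathrm c}^\infty(B_\eps(p_j))$ with $\Vert(\Delta-\lambda_j)\varphi_j\Vert\to0$.

Given $\lambda\in I\cap[\lambda_0,\infty)$, pass to a subsequence with $\lambda_j\to\lambda$. By the spectral theorem, $\chi_I(\Delta)\varphi_j-\varphi_j\to0$, while $\mathbf 1_S\varphi_j=0$. This proves the first assertion. Similarly, $\euler^{-t\Delta}\varphi_j-\euler^{-t\lambda}\varphi_j\to0$ uniformly for $t\in[0,T]$. So the observability inequality
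\[
\Vert\euler^{-T\Delta}\varphi\Vert^2\leq C\int_0^T\Vert\mathbf 1_S\euler^{-t\Delta}\varphi\Vert^2\,\drm t,
\]
which is equivalent to null-controllability in time $T$, fails for every $T$ and $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
Equip the manifolds of Theorem~\ref{thm:main} with their normalized volume measures, and normalize $\varphi_j$ accordingly. By Gromov's compactness theorem and the spectral convergence theorem \cite[Section~7]{CC3}, a subsequence of the $M_j$ converges to a space $Y$, and the $\varphi_j$ converge uniformly to a normalized eigenfunction $\varphi$ with eigenvalue $\lambda$. It vanishes outside the $\eps$-ball about the limit of the $p_j$. The function $\varphi(y)\euler^{\sqrt\lambda t}$ is harmonic on $Y\times\R$.
\end{proof}

We close with the non-collapsed case. The proof combines the harmonic extension of \cite{LR,JL} with the structure of the regular set, which is also the basis of \cite{HL}. We need two known facts.
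\begin{enumerate}[(F1)]
\item Let $Y$ be a pointed limit of complete $n$-manifolds with $\lvert\Ric\rvert\leq K$ and unit balls of volume at least $v_0$. The volume measures converge to $\mathcal H^n$. There is an open set $\mathcal R\subset Y$ of full measure which is a $C^{1,\alpha}$ Riemannian manifold, and on it the convergence is locally $C^{1,\alpha}$, see \cite{And90,CC1}. Each point of $\mathcal R$ is joined to almost every point of $Y$ by a minimizing geodesic in $\mathcal R$, see \cite[Theorem~3.9]{CC2}.
\item Consider a solution of a divergence form elliptic equation $\operatorname{div}(a\nabla U)=0$ with Lipschitz coefficients on a domain in $\R^{n+1}$. If $\nabla U$ vanishes on a set of positive $\mathcal H^n$-measure, then $U$ is constant \cite[Theorem~5.1]{LM}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
We claim that for every $\eta>0$ there is $C_\eta$, uniform over all $M$, $S$ and $x\in M$ under consideration, such that
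\begin{equation}\label{eq:local}
\int_{B_R(x)}U(\cdot,0)^2\leq\eta\int_{B_{4R}(x)\times(-1,1)}U^2+C_\eta\int_{S\cap B_R(x)}U(\cdot,0)^2
\end{equation}
for all real harmonic functions $U$ on $B_{4R}(x)\times(-1,1)$ which are even in the last variable $t$.

Otherwise there are $M_j,S_j,x_j,U_j$ for which the first integral equals one, the second is at most $1/\eta$, and the third tends to zero. By the mean value inequality and the Cheng--Yau gradient estimate, the $U_j$ are uniformly bounded and Lipschitz on $B_{3R}(x_j)\times(-\frac12,\frac12)$. Along a subsequence, $(M_j,x_j)\to(Y,y)$ and $U_j\to U$ uniformly. The limit $U$ is even in $t$ and harmonic over $\mathcal R\cap B_{3R}(y)$, and $\int_{B_R(y)}U(\cdot,0)^2=1$.

By thickness, the volume measures restricted to $S_j\cap B_R(x_j)$ subconverge to a non-zero measure $\mu\leq\mathcal H^n$, and $U(\cdot,0)=0$ holds $\mu$-almost everywhere. So $U(\cdot,0)$ vanishes on a subset of $\mathcal R\cap B_R(y)$ of positive measure. At the density points of this set the full gradient of $U$ vanishes, since $U$ is even. By (F2), $U$ vanishes near $(y_1,0)$ for some $y_1\in\mathcal R\cap B_R(y)$. The geodesics in (F1) from $y_1$ to points of $B_R(y)$ stay in $B_{2R}(y)$. Applying (F2) along them gives $U(\cdot,0)=0$ almost everywhere in $B_R(y)$. This contradiction proves \eqref{eq:local}.

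Now let $\varphi\in\operatorname{Ran}\chi_{[0,E]}(\Delta)$, which we may assume real, and put $U(\cdot,t)=\cosh(t\sqrt\Delta)\varphi$. Sum \eqref{eq:local} over a maximal $R$-separated set of points $x$. By the Bishop--Gromov inequality, the balls $B_{4R}(x)$ have overlap at most $n_0=n_0(n,K,R)$. We obtain
\[
\Vert\varphi\Vert^2_{L^2(M)}\leq2n_0\eta\,\euler^{2\sqrt E}\Vert\varphi\Vert^2_{L^2(M)}+n_0C_\eta\Vert\varphi\Vert^2_{L^2(S)} .
\]
The choice $\eta=\euler^{-2\sqrt E}/(4n_0)$ gives \eqref{UCP}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Alinhac} S.~Alinhac. Non-unicit\'e du probl\`eme de Cauchy. \emph{Ann. of Math.} 117, 1983.
\bibitem{And90} M.~T. Anderson. Convergence and rigidity of manifolds under Ricci curvature bounds. \emph{Invent. Math.} 102, 1990.
\bibitem{And92} M.~T. Anderson. Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem. \emph{Duke Math. J.} 68, 1992.
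\bibitem{BM} N.~Burq and I.~Moyano. Propagation of smallness and control for heat equations. \emph{J. Eur. Math. Soc.} 25, 2023.
\bibitem{CC1} J.~Cheeger and T.~H. Colding. On the structure of spaces with Ricci curvature bounded below.~I. \emph{J. Differential Geom.} 46, 1997.
\bibitem{CC2} J.~Cheeger and T.~H. Colding. On the structure of spaces with Ricci curvature bounded below.~II. \emph{J. Differential Geom.} 54, 2000.
\bibitem{CC3} J.~Cheeger and T.~H. Colding. On the structure of spaces with Ricci curvature bounded below.~III. \emph{J. Differential Geom.} 54, 2000.
\bibitem{DLR} A.~Deleporte, J.~Lagac\'e and M.~Rouveyrol. Metric-uniform spectral inequality for the Laplacian on manifolds with bounded sectional curvature. arXiv:2601.16176.
\bibitem{DR} A.~Deleporte and M.~Rouveyrol. Spectral estimates on hyperbolic surfaces and a necessary condition for observability of the heat semigroup on manifolds. arXiv:2410.01323.
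\bibitem{DZ1} Q.~Deng and X.~Zhao. Failure of strong unique continuation for harmonic functions on RCD spaces. arXiv:2204.13889.
\bibitem{DZ2} Q.~Deng and X.~Zhao. Unique continuation problem on RCD spaces.~I. arXiv:2212.14237.
\bibitem{Don} S.~K. Donaldson. Symplectic submanifolds and almost-complex geometry. \emph{J. Differential Geom.} 44, 1996.
\bibitem{DF} H.~Donnelly and C.~Fefferman. Nodal sets of eigenfunctions on Riemannian manifolds. \emph{Invent. Math.} 93, 1988.
\bibitem{Filonov} N.~Filonov. Second-order elliptic equation of divergence form having a compactly supported solution. \emph{J. Math. Sci.} 106, 2001.
\bibitem{HL} S.~Honda and J.~Lu. Gel'fand's inverse problem under Ricci curvature bounds. arXiv:2602.14527.
\bibitem{Hor} L.~H\"ormander. Differential equations without solutions. \emph{Math. Ann.} 140, 1960.
\bibitem{JL} D.~Jerison and G.~Lebeau. Nodal sets of sums of eigenfunctions. In \emph{Harmonic Analysis and Partial Differential Equations}, Univ. Chicago Press, 1999.
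\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1966.
\bibitem{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20, 1995.
\bibitem{LY} P.~Li and S.-T. Yau. Estimates of eigenvalues of a compact Riemannian manifold. \emph{Proc. Sympos. Pure Math.} 36, 1980.
\bibitem{LM} A.~Logunov and E.~Malinnikova. Quantitative propagation of smallness for solutions of elliptic equations. In \emph{Proceedings of the ICM}, Rio de Janeiro, 2018.
\bibitem{LS} V.~N. Logvinenko and Ju.~F. Sereda. Equivalent norms in spaces of entire functions of exponential type. \emph{Teor. Funktsii Funktsional. Anal. i Prilozhen.} 20, 1974.
\bibitem{Miller} K.~Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch. Rational Mech. Anal.} 54, 1974.
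\bibitem{Plis} A.~Pli\'s. On non-uniqueness in Cauchy problem for an elliptic second order differential equation. \emph{Bull. Acad. Polon. Sci.} 11, 1963.
\bibitem{RT} C.~Rose and M.~Tautenhahn. Unique continuation estimates on manifolds with Ricci curvature bounded below. arXiv:2305.06916.
\bibitem{SS} P.~Stollmann and G.~Stolz. Lower bounds for Dirichlet Laplacians and uncertainty principles. \emph{J. Eur. Math. Soc.} 23, 2021.
\bibitem{Tang} F.~R. Tangherlini. Schwarzschild field in $n$ dimensions and the dimensionality of space problem. \emph{Nuovo Cimento} 27, 1963.
\bibitem{Yomdin} Y.~Yomdin. The geometry of critical and near-critical values of differentiable mappings. \emph{Math. Ann.} 264, 1983.
\bibitem{YC} Y.~Yomdin and G.~Comte. \emph{Tame Geometry with Application in Smooth Analysis}. Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}
\end{document}
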